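\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\CLE}{CLE}

\begin{document}

\title[Random walk on planar dynamical percolation near criticality]{The diffusivity and the mixing time of random walk on planar dynamical percolation at and near criticality}
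\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walk on dynamical site percolation on the triangular lattice, in which each site is refreshed at rate $\mu$ and is open with probability $p$. We determine the mean squared displacement at time $t$ up to constant factors, uniformly in $p\in[1/4,3/4]$, $\mu\in[0,1]$ and $t\ge1$. For $\mu>0$ we do the same for the relaxation and mixing times on tori of every size. In particular, the diffusion constant at $p=1/2$ is $\mu^{48\beta/(48\beta+127)+o(1)}$, where $\beta$ is the resistance exponent of $\CLE_6$. Just below the critical window it is $\mu(1/2-p)^{-127/36+o(1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Overview}

This paper concerns a random walk in a slowly changing percolation configuration on the triangular lattice $\bT$. Fix $p\in(0,1)$ and $\mu\ge0$. At time $0$ the sites are independently open with probability $p$. Each site is then resampled from the same law at the times of its own Poisson process of rate $\mu$. An edge is open when both of its endpoints are open. The walk $(X_t)$ starts at the origin and crosses each adjacent open edge at rate $1$. For $\mu=0$ this is the ant in the labyrinth of de Gennes \cite{dG}. For $\mu>0$ it is the site version of the model of Peres, Stauffer and Steif \cite{PSS15}.

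Away from the critical point the dependence on $\mu$ is simple. As $\mu\to0$, the diffusion constant is of order $\mu$ in the subcritical phase and of order $1$ in the supercritical phase. In the plane, its order at the critical point has remained open. We determine, at and near $p_c=1/2$,
\begin{enumerate}[(i)]
\item the \emph{mean squared displacement} of the walk at all times, and
\item the \emph{mixing time} of the system on a torus.
\end{enumerate}

The answer combines three exponents. A critical cluster of diameter $r$ has about $r^{91/48}$ sites, and there are about $r^{3/4}$ sites whose flip would change it macroscopically. By the recent work of \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}, its effective resistance is about $r^\beta$. The walk therefore needs time $r^{91/48+\beta}$ to explore the cluster, which survives for time $\mu^{-1}r^{-3/4}$. Let $r_\mu$ be the scale at which these two times agree. We prove that the critical diffusion constant is comparable to the conductance of a static critical cluster of diameter $r_\mu$.

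\subsection{Related work}

\subsubsection{Ant in the labyrinth}
Kesten \cite{Kes86b} proved that random walk on the planar incipient infinite cluster is subdiffusive. Miller and Yuan \cite{MY} constructed the resistance form of the $\CLE_6$ gasket and showed that its exponent satisfies $3/4\le\beta\le4/3$. The convergence of the critical resistance metric and of the walk was then proved in \cite{DMMY}, which is our starting point. Those results are for a static configuration with $p$ exactly $1/2$. For $p>p_c$, Chayes and Chayes \cite{CC} proved exponent inequalities for the conductivity. Gu, Hutchcroft and Li \cite{GHL} recently found its order in high dimensions.

\subsubsection{Dynamical percolation}
Dynamical percolation was introduced in \cite{HPS}. Schramm and Steif \cite{SS} showed that on $\bT$ there are exceptional times at criticality with an infinite cluster. Garban, Pete and Schramm found the dimension of these times \cite{GPS10} and the scaling limit of the dynamics \cite{GPS18}.

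For the walk on dynamical bond percolation on a torus of side $n$, the subcritical mixing time is of order $n^2/\mu$ \cite{PSS15}. Hermon and Sousi \cite{HS} extended the upper bound to all $p$, and the supercritical phase is studied in \cite{PSS20}. The closest earlier work at criticality is that of Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJP}. On $\bT$ they bound the diffusion constant above by $\mu^{5/132-o(1)}$. The lower bound that they record for the critical bond model is of order $\mu$.

\subsubsection{Predictions from physics}
The scaling theory of the static ant is due to Gefen, Aharony and Alexander \cite{GAA}. Arguments that balance the exploration time of a cluster against its lifetime go back to the literature on stirred percolation \cite{Lag,GWSB,KB}. We claim no novelty for the heuristic given above.

\subsection{Main results}

Let $\alpha_1(r)$ and $\alpha_4(r)$ be the critical probabilities of one arm and of four alternating arms to distance $r$. Let $\mathfrak q^{\mathrm{res}}_r$ be the normalizing constant of \cite{DMMY}. It is comparable to the median resistance between opposite sides of a critical $r\times r$ box, given that they are connected. Fix continuous, strictly increasing functions on $[1,\infty)$, equal to $1$ at $r=1$, such that for large $r$
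\[
V(r)\asymp r^2\alpha_1(r),\qquad N(r)\asymp r^2\alpha_4(r),\qquad q(r)\asymp\mathfrak q^{\mathrm{res}}_r .
\]
They grow with exponents $91/48$, $3/4$ and $\beta$; see \eqref{eq:growth}. Define the correlation length $L=L(p)$ by $|p-1/2|N(L)=1$, with $L(1/2)=\infty$. The constants in the statements below are absolute.

\begin{thm}\label{thm:msd}
Let $p\in[1/4,3/4]$, $\mu\in[0,1]$ and $t\ge1$. Set
\[
\kappa(r)=\bigl(\mu N(r)+t^{-1}\bigr)V(r),\qquad r_*=\inf\{r\ge1:\kappa(r)q(r)\ge1\},\qquad \xi_*=r_*\wedge L(p).
\]
Then
\[
\E|X_t|^2\asymp\begin{cases}t/q(\xi_*)&\text{if }p\ge1/2,\\ t\,\kappa(\xi_*)&\text{if }p\le1/2.\end{cases}
\]
\end{thm}

For $\mu\in(0,1]$, define $r_\mu$ by $\mu N(r_\mu)V(r_\mu)q(r_\mu)=1$, put $\xi=r_\mu\wedge L(p)$, and let
\[
D(p,\mu)=\begin{cases}1/q(\xi)&\text{if }p\ge1/2,\\ \mu N(\xi)V(\xi)&\text{if }p\le1/2.\end{cases}
\]

\begin{cor}\label{cor:exponents}
For $p\in[1/4,3/4]$, $\mu\in(0,1]$ and $t\ge1/\mu$, we have $\E|X_t|^2\asymp D(p,\mu)\,t$. The critical window $|p-1/2|\le1/N(r_\mu)$ has width $\mu^{36/(48\beta+127)+o(1)}$, and within it
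\[
D(p,\mu)=\mu^{\theta+o(1)}\quad\text{as }\mu\to0,\qquad\text{where}\quad\theta=\frac{48\beta}{48\beta+127}\in\Bigl[\frac{36}{163},\frac{64}{191}\Bigr].
\]
As $p\to1/2$, we have $D(p,\mu)=\mu(1/2-p)^{-127/36+o(1)}$ below the window and $D(p,\mu)=(p-1/2)^{4\beta/3+o(1)}$ above it.
\end{cor}

On the torus $\bT/n\bT$, the position and the configuration together form a Markov chain. It is reversible for the product of the uniform measure and the Bernoulli measure. Let $t_{\mathrm{rel}}$ be the inverse of its spectral gap, and let $t_{\mathrm{mix}}$ be its total variation $1/4$-mixing time from the worst initial state.

\begin{thm}\label{thm:mixing}
For all $n\ge3$, $p\in[1/4,3/4]$ and $\mu\in(0,1]$,
\[
t_{\mathrm{rel}}\asymp\frac{n^2}{D(p,\mu)}+\frac1\mu
\qquad\text{and}\qquad
t_{\mathrm{mix}}\asymp\frac{n^2}{D(p,\mu)}+\frac{\log n}{\mu}.
\]
\end{thm}

\subsection{Discussion}

\subsubsection*{Choice of model}
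We work on $\bT$ because the inputs of Section~\ref{sec:prelim} are available there. Requiring both endpoints of an edge to be open makes the uniform measure reversible, as it is in the bond model. In \cite{GJP} the rule on $\bT$ is phrased in terms of the target site only.

\subsubsection*{The value of $\beta$}
We do not compute $\beta$, and we do not settle the planar Alexander--Orbach conjecture discussed in \cite{DMMY}. The numerical value $\beta\approx0.983$ of \cite{Gra} gives $\theta\approx0.271$. The exponent $127/36$ does not depend on $\beta$.

\subsubsection*{Scaling limits}
Our estimates hold up to constants. We do not prove that the walk in the changing environment has a scaling limit at the scale $r_\mu$.

\subsection*{Outline}
Section~\ref{sec:prelim} lists the results that we use. Section~\ref{sec:outline} turns the problem into a variational one and states three propositions, which are proved in Sections~\ref{sec:resistance}--\ref{sec:lower}. The main results are deduced in Section~\ref{sec:conclusion}. Two standard arm estimates are proved in Appendix~\ref{app:arms}.

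\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We identify $\bT$ with $\Z^2$, the neighbors of $0$ being $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Distances and diameters refer to the supremum norm $|\cdot|$. Let $B(x,r)=\{y:|y-x|\le r\}$ and $\partial B(x,r)=\{y:|y-x|=r\}$. A \emph{scale} is a power of $2$. In the proofs, $r$ and $s$ are scales, and $\delta$ and $\delta'$ are negative powers of $2$. We write $\omega^z$ and $\omega_z$ for the configuration $\omega$ with the site $z$ made open and closed, respectively.

For $\Lambda\subseteq\bT$, let $\cE_\Lambda(f)$ be the sum of $|\nabla f|^2=|f(x)-f(y)|^2$ over the open edges $\{x,y\}\subseteq\Lambda$. Let $R_\Lambda$ be the associated effective resistance, so that
\begin{equation}\label{eq:osc}
|f(x)-f(y)|^2\le R_\Lambda(x,y)\,\cE_\Lambda(f).
\end{equation}
We use the extremal length formula: the conductance between two sets is the minimum of $\sum_ew(e)^2$ over edge weights $w\ge0$ which give length at least $1$ to every open path between the sets. Define
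\[
\Capa(x,r)=\min\{\cE_\bT(f):f=1\text{ on }B(x,r),\ f=0\text{ outside }B(x,2r)\}.
\]
Let $\chi_{x,r}$ be a $[0,1]$-valued minimizer, chosen as a translation covariant function of the configuration in $B(x,3r)$.

\subsection{Arm exponents}

Let $\alpha_j(a,b)$, $j\in\{1,4\}$, be the critical arm probabilities for the annulus $B(0,b)\setminus B(0,a)$. We set $\alpha_j(a,b)=1$ if $b\le a$, and $\alpha_j(b)=\alpha_j(1,b)$. Quasi-multiplicativity states that $\alpha_j(a,b)\asymp\alpha_j(b)/\alpha_j(a)$ for $1\le a\le b$. For each $\eta>0$ and $1\le a\le b$,
\begin{equation}\label{eq:growth}
c_\eta\Bigl(\frac ba\Bigr)^{\gamma-\eta}\le\frac{g(b)}{g(a)}\le C_\eta\Bigl(\frac ba\Bigr)^{\gamma+\eta}
\quad\text{for }(g,\gamma)=\bigl(V,\tfrac{91}{48}\bigr),\ \bigl(N,\tfrac34\bigr),\ (q,\beta).
\end{equation}
For $V$ and $N$ see \cite{LSW,SW}. For $q$ this is shown in the proof of Corollary~1.2 in \cite[Section~10]{DMMY}.

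For $\eps\le1/4$, let $\cP_\eps$ be the set of product measures whose site densities all lie in $[1/2-\eps,1/2+\eps]$. We use two consequences of Kesten's near-critical theory \cite{Kes87,Nol}.
\begin{enumerate}
\item[(P1)] Suppose that $\eps N(r)\le1$. Uniformly over $\cP_\eps$, and on scales up to any fixed multiple of $r$, the RSW estimates hold for both colors. On these scales the probabilities of one arm, four alternating arms, and three alternating arms in a half-plane are comparable to $\alpha_1(a,b)$, $\alpha_4(a,b)$ and $(a/b)^2$.
\item[(P2)] For each $\eta>0$ there is $K$ such that, if $(p-1/2)N(r)\ge K$, then a $5r\times r$ parallelogram has a lengthwise open crossing with probability at least $1-\eta$. If $p<1/2$, then $\P_p[0\leftrightarrow\partial B(0,s)]\lesssim\alpha_1(s\wedge L)e^{-cs/L}$.
\end{enumerate}

Let $H$ be the whole plane, or a closed half-plane bounded by a lattice line parallel to a coordinate axis. For $z\in H$, let $d\in[0,\infty]$ be the distance from $z$ to $\partial H$. Let $\cA_H(z;a,b)$ be the event that
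\begin{itemize}
\item four alternating arms cross $B(z,b\wedge d)\setminus B(z,a)$, and
\item three alternating arms cross $H\cap B(z,b)\setminus B(z,a\vee2d)$.
\end{itemize}
Each requirement is dropped if its outer radius is less than four times its inner radius. The event is empty if $z\notin H$.

\begin{lem}\label{lem:count}
Let $\eps N(s)\le1$, $\P\in\cP_\eps$ and $z_1,\dots,z_m\in B(x,2s)$. Let $T$ be a minimal spanning tree of these points. Then
\begin{equation}\label{eq:mpoint}
\P\Bigl[\bigcap_i\cA_H(z_i;1,s)\Bigr]\le C_m\,\alpha_4(s)\prod_{e\in T}\alpha_4(|e|).
\end{equation}
The number of $z\in B(x,2s)$ for which $\cA_H(z;1,s)$ holds has $L^m$ norm at most $C_mN(s)$.
\end{lem}

\begin{lem}\label{lem:volume}
For all $\delta,\eta>0$ there is $M$ with the following property. Let $p\in[1/4,3/4]$ and $r\le L(p)$. With probability at least $1-\eta$, for every $x\in B(0,4r)$ with $x\leftrightarrow\partial B(x,\delta r)$, the open cluster of $x$ in $B(x,r)$ has at least $V(r)/M$ sites.
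\end{lem}

\subsection{Dynamical percolation results}

Let $\omega$ be critical. Call $z$ \emph{$s$-important} if $\omega$ has four alternating arms across $B(z,s)\setminus B(z,1)$. This does not depend on $\omega(z)$. The first result below is the discrete stability property of \cite{GPS18}. The second is the correlation estimate behind the existence of exceptional times \cite{SS,GPS10}.
\begin{enumerate}
\item[(P3)] Fix $K$ and a $5r\times r$ parallelogram. Let $\mathcal X$ contain each site with probability $K/N(r)$, independently of the other sites and of $\omega$. Consider pairs of configurations that agree with $\omega$ outside $\mathcal X$ and agree with each other at every $\delta r$-important site of $\omega$. The probability that, for some such pair, exactly one of the two crosses the parallelogram lengthwise tends to $0$ as $r\to\infty$ and then $\delta\to0$.
\item[(P4)] There are $\gamma<1$ and $C$ such that the following holds for critical dynamical percolation with rate $1$. For every $s$ and $t\in(0,1]$, the event $A=\{0\leftrightarrow\partial B(0,s)\}$ holds at both times $0$ and $t$ with probability at most $Ct^{-\gamma}\P[A]^2$.
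\end{enumerate}

\subsection{Critical resistances}

The next statement is \cite[Proposition~7.1]{DMMY} with H\"older exponent $1/4$.
\begin{enumerate}
\item[(P5)] For each $\eta>0$ there is $C$ such that, at $p=1/2$ and for every $r$, with probability at least $1-\eta$ the endpoints $y,y'$ of every open path $\gamma\subseteq B(0,r)$ satisfy $R_{B(0,r)}(y,y')\le C(\diam(\gamma)/r)^{1/4}q(r)$.
\end{enumerate}
The complementary bound is implicit in \cite[Section~10]{DMMY}.

\begin{lem}\label{lem:captight}
At $p=1/2$, the random variables $q(r)\Capa(0,r)$ are tight.
\end{lem}
\begin{proof}
The number of clusters of $B(0,3r)$ with diameter at least $r/4$ is tight. By \cite[Theorem~1.1]{DMMY}, each of them converges, under its rescaled resistance metric, to a compact metric space with a continuous map to the plane. Hence, if $c$ is small, then with high probability $R_{B(0,3r)}(x,y)\ge cq(r)$ whenever $|x-y|\ge r/4$.

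By RSW, the BK inequality and Menger's theorem, with high probability there are $M$ sites $u_i$ of $B(0,4r/3)\setminus B(0,r)$ which meet all its open crossings. Likewise there are $M$ such sites $v_j$ in $B(0,2r)\setminus B(0,5r/3)$. Let $f_{ij}$ be the unit potential between $u_i$ and $v_j$ in $B(0,3r)$. The weights $\max_{i,j}|\nabla f_{ij}|$ show that $\Capa(0,r)\le M^2/(cq(r))$.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

\subsection{The variational problem}

We realize the environment by independent uniform labels $U=(U_z)$ in $[0,1]$, each resampled at rate $\mu$. The configuration is $\omega_p=\one\{U\le p\}$. Write $\tau_xU=U_{x+\cdot}$. For $k\in[-\pi,\pi]^2$ and complex $\phi\in L^2$, let
\[
T_t^k\phi(U)=\E\bigl[e^{ik\cdot X_t}\phi(\tau_{X_t}U(t))\bigm|U(0)=U\bigr].
\]
This is a self-adjoint contraction semigroup. Its quadratic form is $\cD_k=\cW_k+\mu I$, where
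\[
\cW_k(\phi)=\frac12\sum_{e\sim0}\E\Bigl[\one\{\{0,e\}\text{ is open}\}\,\bigl|e^{ik\cdot e}\phi\circ\tau_e-\phi\bigr|^2\Bigr],\qquad I(\phi)=\sum_z\E\Var_z\phi,
\]
and $\Var_z$ is the variance in $U_z$. The term $\mu I$ is absent if $\mu=0$. Thus $\cW_k(\phi)$ is the expected energy per site of
\begin{equation}\label{eq:F}
F(x,U)=e^{ik\cdot x}\phi(\tau_xU),
\end{equation}
and it is increasing in $p$. Since $1-e^{-x}\asymp x/(1+x)$ for $x\ge0$, the spectral theorem gives
\begin{equation}\label{eq:var}
1-\E e^{ik\cdot X_t}\asymp\inf_\phi\bigl\{t\,\cD_k(\phi)+\|\phi-1\|_2^2\bigr\}.
\end{equation}
This is a form of the variational principle of \cite{KV}. We use the same notation on the torus, where $k\in(2\pi/n)\Z^2$.

If $\phi=\sum_\sigma\phi_\sigma$ is the Hoeffding decomposition, indexed by finite sets of sites, then $I(\phi)=\sum_\sigma|\sigma|\,\|\phi_\sigma\|_2^2$. In particular $\Var\phi\le I(\phi)$.

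\subsection{Resistances in the critical window}

Even at $p=1/2$, the dynamics forces us to look at other densities. Our first step is to extend the estimates of \cite{DMMY} to scales up to the correlation length.

Consider families of edge-disjoint simple open paths in $B(x,r)$, all but at most one of which have diameter at least $r/4$. Let $S(x,r)$ be the maximum over such families of the sum of the resistances $R_{B(x,3r)}$ between the endpoints of each path. In particular, $S(x,r)$ bounds $R_{B(x,3r)}(y,y')$ whenever $y$ and $y'$ are connected in $B(x,r)$. Set
\[
Y(x,r)=\frac{S(x,r)}{q(r)}+q(r)\Capa(x,r).
\]
This variable depends only on the sites of $B(x,3r)$, and it is bounded for each fixed $r$.

\begin{prop}\label{prop:stability}
There are $c_0,C>0$ such that $\|Y(0,r)\|_{L^{12}(\P)}\le C$ whenever $\P\in\cP_\eps$ and $\eps N(r)\le c_0$.
\end{prop}

The proof adapts Kesten's use of Russo's formula \cite{Kes87}. Opening a site with four arms to distance $s$ changes a conductance by roughly at most the energy within distance $s$ of that site. We do not need to know how the energy is distributed, because these local energies sum to the total.

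\subsection{Test functions}

\begin{prop}\label{prop:upper}
Let $p\in[1/4,3/4]$. For each $k$ there are functions $\phi$ of $\omega_p$ as follows.
\begin{enumerate}[(a)]
\item For each finite $\rho\in[1,L]$, there is $\phi$ with
\[
\cW_k(\phi)\lesssim|k|^2/q(\rho),\qquad\|\phi-1\|_2^2\lesssim|k|^2V(\rho),\qquad I(\phi)\lesssim|k|^2N(\rho)V(\rho).
\]
\item If $p<1/2$, there is $\phi$ with $\cW_k(\phi)=0$, $\|\phi-1\|_2^2\lesssim|k|^2V(L)$ and $I(\phi)\lesssim|k|^2N(L)V(L)$.
\end{enumerate}
The same holds on the torus, provided that $n\ge C\rho$ in part \textup{(a)}.
\end{prop}

We build a static test function at a slightly higher density and average over the additional open sites. A comparison with a higher density is also the starting point of \cite{GJP}.

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
There are $K,r_0,c_1,\delta'>0$ such that the following holds, on $\bT$ and on every torus. Let $p\in[1/4,3/4]$, $r\ge r_0$ and $0<|k|\le c_1/r$. Let $A$ be the event that $0\leftrightarrow\partial B(0,\delta'r/2)$ in $\omega_{1/2}$, and suppose that $\E[|\phi-1|\mid A]\le c_1$.
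\begin{enumerate}[(a)]
\item If $(1/2-p)N(r)\le c_1$, then
\begin{equation}\label{eq:lower}
|k|^2\lesssim q(r)\cW_k(\phi)+\frac1{V(r)}\min\Bigl\{\frac{I(\phi)}{N(r)},\ \|\phi-1\|_2^2\Bigr\}.
\end{equation}
\item If $(p-1/2)N(r)\ge K$, then $|k|^2\lesssim q(r)\cW_k(\phi)$.
\end{enumerate}
\end{prop}

A function $F$ of small energy is nearly constant on each large cluster. When two large clusters touch, one flip merges them. Their two values must then be close, unless that flip changes $F$ at order $V(r)$ sites. A percolation argument shows that chains of touching clusters cross the plane in many disjoint ways.

The hypothesis on $\phi$ concerns the rare event $A$. For the mixing time we verify it by means of (P4). This is where exceptional times enter the argument.

\section{Resistances in the critical window}\label{sec:resistance}

In this section we prove Proposition~\ref{prop:stability}. Fix $\eps$ and let
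\[
u(r)=\sup_{\P\in\cP_\eps}\|Y(0,r)\|_{L^{12}(\P)}.
\]

\subsection{Comparison between scales}

We use two elementary facts. First, for $s\ge4$, a simple path of diameter at least $s/4$ can be cut into consecutive pieces with diameters in $[s/4,s/2]$. To do so, cut whenever the diameter reaches $s/4$, and attach the remainder to the last piece. Second, if $f=\sum_xa_x\chi_x/\sum_x\chi_x$ with $\chi_x\ge0$, then
\begin{equation}\label{eq:quotient}
f(y')-f(y)=\frac{\sum_x(a_x-f(y))(\chi_x(y')-\chi_x(y))}{\sum_x\chi_x(y')}.
\end{equation}

\begin{lem}\label{lem:subadd}
Let $r=Js$ with $J,s\ge64$, and let $G=(s/2)\Z^2\cap B(0,3r)$. Then
\[
Y(0,r)\le CJ^{-3/5}\sum_{x\in G}Y(x,s).
\]
\end{lem}
\begin{proof}
Take a family of paths in the definition of $S(0,r)$, and cut each path of diameter at least $s/4$ as above. At most one of the resulting paths has diameter less than $s/4$. Each of them lies in some $B(x,s)$ with $x\in G\cap B(0,r)$. The triangle inequality and Rayleigh monotonicity give $S(0,r)\le\sum_{x\in G}S(x,s)$.

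Let $g$ be a $(2/r)$-Lipschitz function which equals $1$ on $B(0,5r/4)$ and $0$ outside $B(0,7r/4)$. Let $f=\sum_xg(x)\chi_{x,s}/\sum_x\chi_{x,s}$, with sums over $(s/2)\Z^2$. Then $f$ is admissible for $\Capa(0,r)$. By \eqref{eq:quotient}, $|\nabla f|\lesssim J^{-1}\sum_{x\in G}|\nabla\chi_{x,s}|$, and boundedly many terms are nonzero on each edge. Hence $\Capa(0,r)\lesssim J^{-2}\sum_{x\in G}\Capa(x,s)$.

The lemma follows because $J^{3/5}\lesssim q(r)/q(s)\lesssim J^{7/5}$, by \eqref{eq:growth} and $3/4\le\beta\le4/3$.
\end{proof}

\subsection{The influence of single sites}

Let $\Lambda=B(0,9r)$. Let $\cC$ be the conductance, within the slab $\Sigma=\{x\in\Lambda:r\le x_1\le2r\}$, between its sides $\{x_1=r\}$ and $\{x_1=2r\}$. For a box $Q\subseteq B(0,r)$ of radius $\delta r$, let $\Delta_Q$ be the maximum of $R_\Lambda(y,y')$ over pairs joined by an open path in $Q$. It is $0$ if there are no such pairs.

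\begin{lem}\label{lem:influence}
Suppose that $\eps N(r)\le1$ and that $u(s)\le\bar u$ for all $s\le r$. Let $\lambda>0$, and let $g$ be $1\wedge\lambda\cC$ or $1\wedge\lambda\Delta_Q$. Then, for every $\P\in\cP_\eps$,
\[
\sum_{z\in B(0,3r)}\E|g(\omega^z)-g(\omega_z)|\le C_\delta(1+\bar u)^2N(r).
\]
\end{lem}
\begin{proof}
\textbf{Step 1:} \emph{Sorting the sites.}
Put $r'=\delta r/64$. We may assume that $r'\ge8$. Consider seven choices of $H$: the plane, the two half-planes that define $\Sigma$, and the four that define $Q$. Let $s(z)$ be the smallest scale $s\ge8$ at which $\cA_H(z;1,s)$ fails for all seven. By Lemma~\ref{lem:count}, the expected number of $z\in B(0,3r)$ with $s(z)>r'$ is at most $C_\delta N(r)$. Since $0\le g\le1$, we may discard these sites.

For $8\le s\le r'$ and $x\in s\Z^2$, let $Z(x,s)$ be the set of $z\in B(x,s)\cap B(0,3r)$ with $s(z)=s$. Define
\[
\Xi=\sum_{8\le s\le r'}\ \max_{x\in s\Z^2}|Z(x,s)|\,(1+Y(x,2s))^2.
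\]
By H\"older's inequality and Lemma~\ref{lem:count}, each term of the maximum has $L^4$ norm at most $CN(s)(1+\bar u)^2$. Only $O((r/s)^2)$ values of $x$ contribute. Therefore, by \eqref{eq:growth},
\[
\E\,\Xi\lesssim(1+\bar u)^2\sum_{s\le r}(r/s)^{1/2}N(s)\lesssim(1+\bar u)^2N(r).
\]
Both $s(z)$ and $g(\omega^z)-g(\omega_z)$ are independent of $\omega(z)$. At the cost of a factor $4$, we may thus sum the positive part of this difference over closed sites only or over open sites only. The same applies to its negative part. We show that the resulting sums are at most $C\Xi$.

\textbf{Step 2:} \emph{Opening a site.}
Consider either the conductance $\cC$, or the conductance in $\Lambda$ between two distinct sites $y,y'$ that are connected in $\Lambda$. Let $f$ be the optimal unit potential. In the first case, extend it to $\Lambda$ by its boundary values. The conductance is then $\cE_\Lambda(f)$. Let $z\in Z(x,s)$ be closed, and in the second case assume that $y\notin B(x,4s)$. We claim that opening $z$ increases the conductance by at most
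\begin{equation}\label{eq:increment}
\bigl(1+2Y(x,2s)^2\bigr)\,\cE_{B(x,6s)}(f).
\end{equation}

Let $h$ be the largest oscillation of $f$ on an open cluster of $B(x,2s)$. By \eqref{eq:osc}, $h^2\le S(x,2s)\cE_{B(x,6s)}(f)$. Take a simple $\omega^z$-open path between the terminals which passes through $z$. In the first case we take it in $\Sigma$, meeting the two sides only at its endpoints. Let $a,b$ be the neighbors of $z$ on the path, with $a=z$ if $z$ is an endpoint. We first check that
\begin{equation}\label{eq:jump}
|f(a)-f(b)|\le2h.
\end{equation}

In the second case, $a$ and $b$ are connected in $\omega$ through $y$ and $y'$. If their clusters in $B(z,s)$ were distinct, both would reach $\partial B(z,s)$. This would give four alternating arms, contrary to $s(z)=s$.

In the first case, let $\ell$ be the side of $\Sigma$ closest to $z$, at distance $d$. The clusters of $a$ and $b$ in $\Sigma\cap B(z,s)$ each reach $\ell$ or $\partial B(z,s)$; here the cluster of $a$ is $\{z\}$ if $a=z$. If they coincide, or if both meet $\ell$, then \eqref{eq:jump} holds. Otherwise they give four alternating arms to distance $d\wedge s$, and one of them reaches $\partial B(z,s)$ without meeting $\ell$. By duality, this cluster is flanked by two closed crossings of $\Sigma\cap B(z,s)\setminus B(z,1\vee2d)$. This again contradicts $s(z)=s$.

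Give the edges at $z$ weight $0$, and give the $\omega$-open edges the weight $w=|\nabla f|+2h|\nabla\chi_{x,2s}|$. A path between the terminals that avoids $z$ has length at least $1$. A path through $z$ receives at least $1-2h$ from the first term, by \eqref{eq:jump}. It receives at least $2h$ from the second, because it leaves $B(x,4s)$. So $w$ is admissible for $\omega^z$, and
\[
\sum_ew(e)^2\le\cE_\Lambda(f)+\cE_{B(x,6s)}(f)+8h^2\Capa(x,2s).
\]
Since $4S\cdot\Capa\le Y^2$, this proves \eqref{eq:increment}. For fixed $s$ the boxes $B(x,6s)$ have bounded overlap. The sum of the increments over all these $z$ is therefore at most $C\Xi\,\cE_\Lambda(f)$.

This settles the case $g=1\wedge\lambda\cC$, since $g$ can increase only if $\lambda\cE_\Lambda(f)<1$.

Now let $g=1\wedge\lambda\Delta_Q$, and let $y,y'$ attain $\Delta_Q(\omega)>0$. They remain connected in $Q$ when $z$ is opened. Hence $g(\omega)-g(\omega^z)$ is at most the relative increase of the conductance between them. The sites that were excluded by the condition $y\notin B(x,4s)$ number at most $C\Xi$. It follows that the sum of $(g(\omega)-g(\omega^z))_+$ over closed $z$ is at most $C\Xi$.

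\textbf{Step 3:} \emph{Closing a site.}
It remains to sum $(g(\omega)-g(\omega_z))_+$ over open $z$, for $g=1\wedge\lambda\Delta_Q$. Let $y,y'$ be as above. Closing a site increases resistances, so $z$ contributes only if it lies on every open path from $y$ to $y'$ in $Q$.

Suppose that such a site $z$ belongs to $Z(x,s)$ and that $y,y'\notin B(z,s)$. Then $Q$ contains two open arms from neighbors of $z$ to $\partial B(z,s)$ which are not connected in $Q\setminus\{z\}$. Let $d$ be the distance from $z$ to the closest side of $Q$. We obtain four alternating arms to distance $d\wedge s$. We also obtain a closed arm between the two open ones in $Q\cap B(z,s)\setminus B(z,1\vee2d)$. This contradicts $s(z)=s$. So $y$ or $y'$ lies in $B(x,2s)$, and at most $C\Xi$ sites contribute.
\end{proof}

\subsection{Bootstrapping}

The point of the next lemma is that $M$ does not depend on $\bar u$.

\begin{lem}\label{lem:quantile}
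For every $\eta>0$ there is $M=M(\eta)$, and for every $\bar u$ there is $c(\eta,\bar u)\in(0,1]$, with the following property. If $\eps N(r)\le c(\eta,\bar u)$ and $u(s)\le\bar u$ for all $s\le r$, then $\P[Y(0,r)>M]\le\eta$ for all $\P\in\cP_\eps$.
\end{lem}
\begin{proof}
We may assume that $\P$ has density $1/2$ outside $B(0,3r)$. Let $\cC_1,\dots,\cC_4$ be $\cC$ and its analogues in the other three coordinate directions. By extremal length, $\Capa(0,r)\le\sum_i\cC_i$, and each $\cC_i$ is at most a sum of boundedly many terms $\Capa(x,r/8)$. By Lemma~\ref{lem:captight}, we can fix $M_1\ge1$ so that each $1\wedge(q(r)\cC_i/M_1)$ has critical expectation at most $\eta/16$.

Take $O(\delta^{-2})$ boxes $Q\subseteq B(0,r)$ of radius $\delta r$ such that every subset of $B(0,r)$ of diameter at most $\delta r$ lies in one of them. Let $\Delta=\max_Q\Delta_Q$. By (P5), we can fix $\delta\le1/4$ so that $1\wedge(16M_1\Delta/q(r))$ has critical expectation at most $\eta/16$. Both $M_1$ and $\delta$ depend only on $\eta$. By increasing $M$, we may assume that $\delta r$ is large.

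Interpolate the site densities linearly between $\P_{1/2}$ and $\P$. By Russo's formula and Lemma~\ref{lem:influence}, each of the five expectations changes by at most $C_\delta(1+\bar u)^2\eps N(r)$. We choose $c(\eta,\bar u)$ to make this at most $\eta/16$. Then, with $\P$-probability at least $1-5\eta/8$,
\begin{equation}\label{eq:event}
\Capa(0,r)\le\frac{4M_1}{q(r)}\qquad\text{and}\qquad\Delta\le\frac{q(r)}{16M_1}.
\end{equation}

For $y,y'\in B(0,r)$, multiplying the unit potential in $B(0,3r)$ by $\chi_{0,r}$ gives
\[
R_\Lambda(y,y')^{-1}\le2R_{B(0,3r)}(y,y')^{-1}+2\Capa(0,r).
\]
On the event \eqref{eq:event}, the endpoints of every open path in $B(0,r)$ of diameter at most $\delta r$ therefore satisfy $R_{B(0,3r)}(y,y')\le4\Delta\le q(r)$. Cutting longer paths into pieces, we obtain $S(0,r)\le(1+m)q(r)$. Here $m$ is the maximal number of edge-disjoint open paths in $B(0,r)$ of diameter at least $\delta r/2$.

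Each of these paths crosses one of $O(\delta^{-2})$ annuli of a fixed modulus. By (P1), the BK inequality and Menger's theorem, $m$ is tight, uniformly in $r$ and $\P$. This gives the required $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stability}]
Rosenthal's inequality \cite{Ros} states that independent variables $\zeta_i\ge0$ satisfy $\|\sum\zeta_i\|_{12}\lesssim\sum\E\zeta_i+(\sum\E\zeta_i^{12})^{1/12}$. The $O(J^2)$ terms in Lemma~\ref{lem:subadd} split into boundedly many independent families. Suppose that $\P[Y(0,s)>M]\le\eta$ for all $\P\in\cP_\eps$. Then $\E Y(x,s)\le M+\eta^{1/2}u(s)$, and so
\begin{equation}\label{eq:recursion}
u(Js)\le C_1J^{7/5}\bigl(M+\eta^{1/2}u(s)\bigr)+C_1J^{-13/30}u(s).
\end{equation}
Fix $J\ge64$ with $C_1J^{-13/30}\le1/4$. Then fix $\eta$ with $C_1J^{7/5}\eta^{1/2}\le1/4$, and let $M=M(\eta)$. Choose $\bar u\ge2C_1J^{7/5}M$ larger than the deterministic bound on $Y(0,r)$ for $r\le64J$. Finally, put $c_0=c(\eta,\bar u)$.

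Let $r>64J$ satisfy $\eps N(r)\le c_0$, and suppose that $u\le\bar u$ at all smaller scales. Lemma~\ref{lem:quantile} applies at the scale $s=r/J$, so \eqref{eq:recursion} gives $u(r)\le\bar u$. The proposition follows by induction.
\end{proof}

\section{Test functions}\label{sec:upper}

\begin{lem}\label{lem:smoothing}
Let $p<p'<1$, let $\psi$ be a function of $\omega_{p'}$, and let $\phi=\E[\psi\mid\omega_p]$. Then $\cW_k(\phi)$ at density $p$ is at most $\cW_k(\psi)$ at density $p'$. Moreover,
\[
\|\phi-1\|_2\le\|\psi-1\|_2\qquad\text{and}\qquad I(\phi)\le\frac{\|\psi-1\|_2^2}{p'-p}.
\]
\end{lem}
\begin{proof}
The first two claims follow from Jensen's inequality and $\omega_p\le\omega_{p'}$. The correlation coefficient $a$ of $\omega_p(z)$ and $\omega_{p'}(z)$ satisfies $1-a^2=(p'-p)/(p'(1-p))\ge p'-p$. Expanding in the two Fourier--Walsh bases gives $\|\phi_\sigma\|_2=a^{|\sigma|}\|\psi_\sigma\|_2$. The last claim follows since $ja^{2j}\le(1-a^2)^{-1}$ for every $j\ge1$.
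\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
(a) If $\rho$ is bounded by an absolute constant, take $\phi=1$. Otherwise put $p'=1/2+2/N(\rho)$, so that $p'-p\ge1/N(\rho)$. Choose a scale $r\asymp\rho$ with $(p'-1/2)N(r)\le c_0$.

We define a function $F$ from $\omega_{p'}$, regarding closed sites as clusters of size one. If the cluster of $x$ has diameter less than $r$, let $F(x)$ be the average of $e^{ik\cdot y}$ over that cluster. Otherwise let
\[
F(x)=\frac{\sum_{y}e^{ik\cdot y}\chi_{y,r}(x)}{\sum_y\chi_{y,r}(x)},
\]
where $y$ runs over all sites. Then $F$ has the form \eqref{eq:F} for $\psi=F(0)$. If $d$ is the diameter of the cluster of $0$, then $|\psi-1|\lesssim|k|(d\wedge r)$. By (P1),
\[
\|\psi-1\|_2^2\lesssim|k|^2\sum_{s\le r}s^2\alpha_1(s)\lesssim|k|^2V(r).
\]
The function $F$ is constant on small clusters. On the other open edges, \eqref{eq:quotient} gives $|\nabla F|\lesssim|k|r^{-1}\sum_y|\nabla\chi_{y,r}|$. The sum has $O(r^2)$ nonzero terms, so $|\nabla F|^2\lesssim|k|^2\sum_y|\nabla\chi_{y,r}|^2$. By translation invariance and Proposition~\ref{prop:stability},
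\[
\cW_k(\psi)\lesssim|k|^2\,\E_{p'}\Capa(0,r)\lesssim|k|^2/q(r).
\]
Now apply Lemma~\ref{lem:smoothing}. The construction has range $O(r)$, so it also works on the torus.

(b) Put $p'=(p+1/2)/2$. Then $L(p')\asymp L$ and $p'-p=1/(2N(L))$. Let $\psi$ be the average of $e^{ik\cdot y}$ over the cluster of $0$ in $\omega_{p'}$. Then $\cW_k(\psi)=0$, and (P2) gives $\|\psi-1\|_2^2\lesssim|k|^2\E d^2\lesssim|k|^2V(L)$. On the torus, $d\le n$ and the arm probabilities to distances below $n/3$ are unchanged, so the same bound holds. Apply Lemma~\ref{lem:smoothing} again.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section we prove Proposition~\ref{prop:lower}. In case (a) we may assume that $p\le1/2$, because $\cW_k$ is increasing in $p$.

\subsection{Good boxes}

Write $\omega=\omega_{1/2}$, $\omega^-=\omega_{p\wedge1/2}$ and $\eps=K/N(r)$. We mark some of the sites that are closed in $\omega$. In case (a), each of them is marked with probability $2\eps$, using coins that are independent of $U$. In case (b), we mark the sites with $1/2<U_z\le1/2+\eps$; these are open in $\omega_p$. In both cases, opening the marked sites in $\omega$ yields percolation of density $1/2+\eps$.

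Call a site \emph{important} if it is $\delta r$-important, and let $Z$ be the set of marked sites that are important in $\omega$. Let $\cK_x$ be the cluster of $x$ in $B(x,r)$ for $\omega^-$. Call $x$ \emph{heavy} if $x\leftrightarrow\partial B(x,\delta'r)$ in $\omega^-$ and $|\cK_x|\ge V(r)/M$.

\begin{lem}\label{lem:good}
For every $\eta>0$ one can choose $K,\delta,\delta',M$ so that, for all small $c_1$ and all large $r$, the following hold with probability at least $1-\eta$.
\begin{enumerate}
\item[\textup{(G1)}] Each of $[-2r,3r]\times[0,r]$ and $[0,r]\times[-2r,3r]$ is crossed lengthwise by a simple path whose sites are open in $\omega^-$ or belong to $Z$.
\item[\textup{(G2)}] Distinct sites of $Z\cap B(0,3r)$ are more than $4\delta'r$ apart.
\item[\textup{(G3)}] Every $x\in B(0,4r)$ with $x\leftrightarrow\partial B(x,\delta'r)$ in $\omega^-$ is heavy.
\item[\textup{(G4)}] $S(0,8r)\le Mq(r)$ in $\omega^-$.
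\item[\textup{(G5)}] For each $z\in Z\cap B(0,3r)$, the configuration $\omega^z$ has at most $MN(r)$ important sites in $B(0,3r)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (P2), choose $K\ge1$ so that both parallelograms are crossed with high probability at density $1/2+\eps$. For $c_1\le1$, we can realize the marked sites, and the sites where $\omega^-\neq\omega$, inside an independent random set $\mathcal X$ of density $2\eps$. Choose $\delta$ so that the probability in (P3) is small for this set.

Let $m$ be the number of important sites of $\omega$ in $B(0,3r)$. By Lemma~\ref{lem:count}, $\|m\|_2\le C_\delta N(r)$. So $\omega^-$ agrees with $\omega$ at all these sites, except with probability $C_\delta c_1$. On this event we apply (P3) to two configurations: $\omega$ with all marked sites opened, and $\omega^-$ with $Z$ opened. This gives (G1).

By \eqref{eq:mpoint} for two points, the probability that (G2) fails is at most
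\[
C_\delta\,\eps^2r^2\alpha_4(r)\sum_{|y|\le4\delta'r}\alpha_4(|y|)\le C_{\delta,K}\frac{N(\delta'r)}{N(r)}.
\]
This is small for a suitable $\delta'\le\delta/4$. The probability that (G5) fails is at most $4\eps\,\E[m\one\{m>MN(r)\}]\le C_{\delta,K}/M$. Finally, (G3) and (G4) are likely for large $M$, by Lemma~\ref{lem:volume} and Proposition~\ref{prop:stability}.
\end{proof}

Call $v\in\Z^2$ \emph{good} if the translates of (G1)--(G5) by $rv$ hold. This event depends only on the labels and coins in $B(rv,24r)$. For small $\eta$, the good sites thus dominate supercritical site percolation on the square lattice \cite{LSS}. We fix such an $\eta$, and with it $K,\delta,\delta'$ and $M$. By \cite[Theorem~11.1]{Kes82}, there is $c_2>0$ such that, for all large $J$,
\begin{equation}\label{eq:crossings}
\P\bigl[\,[0,J]\times[0,J/4]\text{ has at least }c_2J\text{ disjoint good left--right crossings}\bigr]\ge3/4.
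\end{equation}

For good $v$, take the two paths in (G1). Trim them to crossings of $rv+[-r,2r]\times[0,r]$ and $rv+[0,r]\times[-r,2r]$, and let $\Gamma_v$ be their union. By planarity, $\Gamma_v$ is connected, and it meets $\Gamma_{v'}$ for every good neighbor $v'$ of $v$ in the square lattice. By (G2), each site of $\Gamma_v\setminus Z$ lies on an $\omega^-$-open part of an untrimmed path with diameter at least $2\delta'r$. It is therefore heavy, by (G3). Choose a site $x_v\in\Gamma_v\setminus Z$.

\subsection{Oscillation in a good box}

Let $F$ be given by \eqref{eq:F}. Let $\Theta$ be the right-hand side of the inequality claimed in the relevant part of Proposition~\ref{prop:lower}.

\begin{lem}\label{lem:local}
There are random variables $e_v,b_v\ge0$ with $\E e_v\lesssim r^2\Theta$ and $\E b_v\lesssim\E[|\phi-1|\mid A]$ such that, for good $v$ and good neighbors $v'$ of $v$,
\begin{align}
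|F(x_v,U)-F(x_{v'},U)|&\lesssim e_v^{1/2}+e_{v'}^{1/2},\label{eq:step}\\
|F(x_v,U)-e^{ik\cdot rv}|&\le Ce_v^{1/2}+b_v+10|k|r.\label{eq:anchor}
\end{align}
\end{lem}
\begin{proof}
Let $W_v(U)$ be the energy of $F(\cdot,U)$ in $B(rv,24r)$ for the configuration $\omega_p$. Then $\E W_v\lesssim r^2\cW_k(\phi)$. Suppose that $v$ is good. Since $\omega^-\le\omega_p$, (G4) and \eqref{eq:osc} give
\begin{equation}\label{eq:within}
|F(x,U)-F(y,U)|^2\le Mq(r)W_v(U)\quad\text{if $x,y$ are $\omega^-$-connected in }B(rv,8r).
\end{equation}

Next let $x,y$ be heavy neighbors of a site $z\in Z\cap B(rv,3r)$. In case (b), $z$ is open in $\omega_p$, so $|F(x,U)-F(y,U)|^2\le2W_v(U)$. In this case we set $e_v=q(r)W_v(U)$.

In case (a), obtain $U^z$ from $U$ by replacing $U_z$ with an independent uniform variable on $[0,p]$. This joins $\cK_x$ to $\cK_y$. By (G4), the squared oscillation of $F(\cdot,U^z)$ on $\cK_x\cup\cK_y$ is then at most $Cq(r)W_v(U^z)$. Compare the averages of $F(\cdot,U)$ and $F(\cdot,U^z)$ over $\cK_x$, and likewise over $\cK_y$. Each of these sets has at least $V(r)/M$ sites. Together with \eqref{eq:within}, this gives
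\[
|F(x,U)-F(y,U)|^2\lesssim q(r)W_v(U)+q(r)W_v(U^z)+H_{v,z},
\]
where
\[
H_{v,z}=\frac1{V(r)}\sum_{y'\in B(rv,5r)}|F(y',U^z)-F(y',U)|^2.
\]
In this case we set
\[
e_v=q(r)W_v(U)+\one\{v\text{ is good}\}\sum_{z\in Z\cap B(rv,3r)}\bigl(q(r)W_v(U^z)+H_{v,z}\bigr).
\]

By (G2), each $\Gamma_v$ contains boundedly many sites of $Z$. Follow $\Gamma_v$ from $x_v$ to a site of $\Gamma_v\cap\Gamma_{v'}$, and then follow $\Gamma_{v'}$ to $x_{v'}$. We use \eqref{eq:within} on the open parts, and the bound for heavy neighbors at each site of $Z$. This proves \eqref{eq:step}.

We now bound $\E e_v$ in case (a). The law of $U^z$ has density at most $4$ with respect to that of $U$. Let $E_z$ be the event that $z$ is important and that $B(rv,3r)$ contains at most $MN(r)$ important sites. If $v$ is good and $z\in Z\cap B(rv,3r)$, then $U^z\in E_z$ by (G5). The coins are independent of the labels. Hence, for every function $G\ge0$ of the labels,
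\begin{equation}\label{eq:resample}
\E\Bigl[\one\{v\text{ is good}\}\sum_{z\in Z\cap B(rv,3r)}G(U^z)\Bigr]\le8\eps\sum_{z\in B(rv,3r)}\E[\one_{E_z}G]\le8KM\,\E G.
\end{equation}
The choice $G=W_v$ controls the terms $W_v(U^z)$.

For the terms $H_{v,z}$ we have two bounds. Using only that $z$ is marked, their expected sum is at most
\[
2\eps\sum_z\E H_{v,z}\lesssim\frac{r^2I(\phi)}{N(r)V(r)}.
\]
Alternatively, put $G(U)=\sum_{y\in B(rv,5r)}|\phi(\tau_yU)-1|^2$, so that $H_{v,z}\le2(G(U)+G(U^z))/V(r)$. By (G2) and \eqref{eq:resample}, the expected sum is at most $Cr^2\|\phi-1\|_2^2/V(r)$. Thus $\E e_v\lesssim r^2\Theta$.

Finally, let
\[
b_v=\frac{M}{V(r)}\sum_{y\in B(rv,5r)}\one_A(\tau_yU)\,|\phi(\tau_yU)-1|.
\]
The bound on $\E b_v$ holds because $r^2\P[A]\lesssim V(r)$. The cluster $\cK_{x_v}$ has diameter at least $\delta'r$ and is open in $\omega$, so $\tau_yU\in A$ for all its sites $y$. The average of $F(\cdot,U)$ over this cluster is therefore within $b_v+10|k|r$ of $e^{ik\cdot rv}$. Together with \eqref{eq:within}, this gives \eqref{eq:anchor}.
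\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

By symmetry, assume that $|k|=|k_1|$. Let $J=\lfloor1/(|k|r)\rfloor$ and $\mathcal R=\Z^2\cap([0,J]\times[0,J/4])$. Take $c_1\le1/500$ small enough that \eqref{eq:crossings} applies. On the torus we have $Jr\le n/(2\pi)$, so the boxes involved do not wrap around.

On the left side of $\mathcal R$ we have $|k\cdot rv|\le1/4$. On the right side we have $0.74\le|k\cdot rv|\le5/4$. The values of $e^{ik\cdot rv}$ on the two sides therefore differ by at least $2/5$.

If $c_1$ is small, Markov's inequality shows that, with probability at least $3/4$, at most $c_2J/2$ sites on these two sides have $b_v>1/50$. By \eqref{eq:crossings}, with probability at least $1/2$ there are then at least $c_2J/2$ disjoint good crossings whose endpoints satisfy $b_v\le1/50$. By \eqref{eq:step} and \eqref{eq:anchor}, the sum of $e_v^{1/2}$ along each of them is bounded below by a positive constant.

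On this event $\sum_{v\in\mathcal R}e_v^{1/2}\gtrsim J$, and the Cauchy--Schwarz inequality gives $\sum_{v\in\mathcal R}e_v\gtrsim1$. Taking expectations, we obtain $1\lesssim J^2r^2\Theta\le|k|^{-2}\Theta$. \qed

\section{Displacement and mixing}\label{sec:conclusion}

We first record a version of \eqref{eq:lower} for bounded scales. Each edge is open with probability at least $1/16$, so $\cW_k(1)\gtrsim|k|^2$. The triangle inequality then gives $|k|^2|\E\phi|^2\lesssim\cW_k(\phi)+\Var\phi$. Consequently,
\begin{equation}\label{eq:unit}
\text{if }|\E\phi|\ge1/2,\text{ then \eqref{eq:lower} holds with $r=1$, for every }k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:msd}]
Note that $1\le\kappa(r_*)q(r_*)\le2$.

Insert the test function of Proposition~\ref{prop:upper}(a), with $\rho=\xi_*$, into \eqref{eq:var}. This gives
\[
1-\E e^{ik\cdot X_t}\lesssim|k|^2t\bigl(q(\xi_*)^{-1}+\kappa(\xi_*)\bigr)\lesssim|k|^2t/q(\xi_*).
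\]
If $p<1/2$ and $\xi_*=L$, part (b) gives the bound $C|k|^2t\kappa(L)$ instead. Let $k\to0$ along the coordinate axes. Fatou's lemma yields the upper bound in all cases.

For the lower bound, let $m$ be the claimed order of $\E|X_t|^2$. We have $1-\E e^{ik\cdot X_t}\lesssim|k|^2\E|X_t|^2$. It is therefore enough to show, for one $k\ne0$ and all $\phi$, that
\[
\Psi(\phi):=t\cD_k(\phi)+\|\phi-1\|_2^2\gtrsim|k|^2m.
\]
We may restrict to functions with $\|\phi-1\|_2^2\le|k|^2m$. Once $r$ has been chosen, these satisfy the hypotheses on $\phi$ in Proposition~\ref{prop:lower} and \eqref{eq:unit} for all sufficiently small $k$.

If $\xi_*$ is large, choose a scale $r\asymp\xi_*$ with $r\ge r_0$ and $|p-1/2|N(r)\le c_1$. Otherwise take $r=1$. The minimum in \eqref{eq:lower} is at most $\Psi(\phi)/(\mu tN(r)+1)$. Hence
\[
|k|^2\lesssim\bigl(q(r)+\kappa(r)^{-1}\bigr)\frac{\Psi(\phi)}t\lesssim\frac{\Psi(\phi)}{t\kappa(\xi_*)}.
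\]
This is the required bound if $p\le1/2$ or $\xi_*=r_*$. In the remaining case, $p>1/2$ and $\xi_*=L$. Here we apply Proposition~\ref{prop:lower}(b) at a scale $r\asymp L$ with $r\ge r_0$ and $(p-1/2)N(r)\ge K$. It gives $\Psi(\phi)\gtrsim|k|^2t/q(L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponents}]
If $t\ge1/\mu$, then $\kappa\asymp\mu NV$, so $\xi_*\asymp\xi$. The exponents follow from \eqref{eq:growth} and $3/4+91/48=127/48$.
\end{proof}

We now turn to the torus. Write $D=D(p,\mu)$ and $\lambda(k)=\inf_\phi\cD_k(\phi)/\|\phi\|_2^2$.

\begin{lem}\label{lem:modes}
On every torus, $\lambda(k)\gtrsim\mu\wedge D|k|^2$.
\end{lem}
\begin{proof}
Let $A$ be a critical one-arm event of any radius, and let $g=\one_A/\P[A]$. By (P4), $\sum_\sigma e^{-t|\sigma|}\|g_\sigma\|_2^2\le Ct^{-\gamma}$. Integrating over $t\in(0,1]$ gives $\sum_{\sigma\ne\varnothing}|\sigma|^{-1}\|g_\sigma\|_2^2\lesssim1$. By the Cauchy--Schwarz inequality, every $\psi\in L^2$ satisfies
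\begin{equation}\label{eq:exceptional}
\bigl|\E[\psi\mid A]-\E\psi\bigr|\lesssim I(\psi)^{1/2}.
\end{equation}

Let $k\neq0$. It is enough to consider $\phi$ with $\cD_k(\phi)\le\eta\mu\|\phi\|_2^2$, where $\eta$ is a small constant. Then $\Var\phi\le\eta\|\phi\|_2^2$. We may thus normalize $\phi$ so that $\E\phi=1$, $\|\phi\|_2^2\le2$ and $I(\phi)\le2\eta$. Apply \eqref{eq:exceptional} to $\psi=|\phi-1|$, for which $I(\psi)\le I(\phi)$. If $\eta$ is small, we obtain $\E[|\phi-1|\mid A]\le c_1$, whatever the radius of $A$.

Put $\rho=1\vee(\xi\wedge|k|^{-1})$. If $\rho$ is large, use Proposition~\ref{prop:lower}(a) at a scale $r$ which is a small multiple of $\rho$. Otherwise use \eqref{eq:unit}. Since $\mu N(\rho)V(\rho)q(\rho)\le1$, in both cases
\[
\cD_k(\phi)\gtrsim|k|^2\mu N(\rho)V(\rho).
\]
Let $C_2$ be a large constant. If $|k|^{-1}\le C_2\xi$, then $\rho\asymp|k|^{-1}$, and $N(\rho)V(\rho)\gtrsim\rho^2$ gives $\cD_k(\phi)\gtrsim\mu$. Otherwise $\rho=\xi$, and the bound reads $\cD_k(\phi)\gtrsim D|k|^2$, unless $p>1/2$ and $\xi=L$. In that last case, Proposition~\ref{prop:lower}(b) applies at a scale $r\asymp L$ and gives the same conclusion.
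\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Every function of the position and the configuration has an orthogonal decomposition $g(x,\omega)=\sum_ke^{ik\cdot x}g_k(\tau_x\omega)$, where
\[
g_k(\omega)=n^{-2}\sum_xe^{-ik\cdot x}g(x,\tau_{-x}\omega).
\]
The semigroup of the chain acts on $g_k$ by $T_t^k$.

\textbf{Step 1:} \emph{The relaxation time.}
We have $\cD_0(\phi)\ge\mu\Var\phi$. Together with Lemma~\ref{lem:modes}, this shows that the spectral gap is at least $c(\mu\wedge Dn^{-2})$.

The centered number of open sites is an eigenfunction, so the gap is at most $\mu$. If $n\ge C\xi$, take $k=(2\pi/n,0)$. Proposition~\ref{prop:upper} provides $\phi$ with $\|\phi-1\|_2\le1/2$ and $\cD_k(\phi)\lesssim Dn^{-2}$, so the gap is at most $CDn^{-2}$. If $n\le C\xi$, then $n^2/D\lesssim\xi^2/(\mu N(\xi)V(\xi))\lesssim1/\mu$, and the first bound suffices.

\textbf{Step 2:} \textit{Lower bound on the mixing time.}
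For a reversible chain in continuous time, $t_{\mathrm{mix}}\gtrsim t_{\mathrm{rel}}$. Next, start with all sites open. At time $(\log n)/(2\mu)$, the number of open sites has mean $pn^2+(1-p)n^{3/2}$ and variance at most $n^2$. So $t_{\mathrm{mix}}\gtrsim\mu^{-1}\log n$ for large $n$. For bounded $n$ this follows from $t_{\mathrm{rel}}\ge1/\mu$.

\textbf{Step 3:} \emph{Upper bound on the mixing time.}
Let $t_0=C\mu^{-1}\log n$ with $C$ large. Start from any state, and let $g$ be the density of the chain at time $t_0$ with respect to its stationary law. The configuration alone has density at most $(1+4e^{-\mu t_0})^{n^2}\le2$, so $g\le2n^2$. Since $\E g_0=1$, we obtain
\[
\|T^0_{t_0}g_0-1\|_2\le2n^2e^{-\mu t_0}\le1/10.
\]
Moreover $|g_k|\le g_0$, and hence $|T^k_{t_0}g_k|\le T^0_{t_0}g_0$ pointwise. By Lemma~\ref{lem:modes}, the squared $L^2$ distance from stationarity at time $2t_0+t$ is at most
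\[
\frac1{100}+2\sum_{k\ne0}e^{-2t\lambda(k)}\le\frac1{100}+2n^2e^{-c\mu t}+2\sum_{j\in\Z^2\setminus\{0\}}e^{-cD|j|^2t/n^2}.
\]
This is less than $1/4$ when $t$ is a large multiple of $n^2/D+\mu^{-1}\log n$. The total variation distance is then less than $1/4$.
\end{proof}

\appendix

\section{Arm calculations}\label{app:arms}

Neither argument is new. The first follows the multi-point estimates of \cite{Kis}; see also \cite[Appendix~A]{DMMY}. The second follows Kesten's volume estimates \cite{Kes86a}.

\subsection{Counting four-arm points}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
The event $\cA_H(z;a,b)$ depends only on $B(z,b)\setminus B(z,a)$. It contains $\cA_H(z;1,s)$ when $1\le a\le b\le s$. By (P1) and \eqref{eq:growth}, its probability is at most $C\alpha_4(a,b)$.

Call a scale $a\le s$ \emph{clean} if no distance $|z_i-z_j|$ lies in $[a/8,8a]$. All but $O(m^2)$ scales are clean. Let $[a,b]$ be a maximal run of consecutive clean scales. The points split into groups, with distances less than $a/8$ within a group and more than $8b$ between groups. The number of groups is one more than the number of edges of $T$ longer than $b$.

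For each run and each group, choose a point $z$ of the group and take the annulus $B(z,b)\setminus B(z,a)$. All these annuli are disjoint. Independence and quasi-multiplicativity now give \eqref{eq:mpoint}. Summing over the points and the trees bounds the $m$th moment by
\[
C_m\,s^2\alpha_4(s)\Bigl(\sum_{|y|\le4s}\alpha_4(|y|)\Bigr)^{m-1}\le C_m'N(s)^m.\qedhere
\]
\end{proof}

\subsection{The volume of large clusters}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
We may assume that $\delta\le1/8$ and that $a=\delta r$ is large. An open path from $x$ to $\partial B(x,a)$ crosses, in the short direction, one of $O(\delta^{-2})$ fixed parallelograms $\Pi\subseteq B(x,3a)$ with sides $a/2$ and $4a$. Fix such a $\Pi$, say with horizontal short direction. Let $\gamma_1,\gamma_2,\dots$ be its successive lowest disjoint open left--right crossings. Every open crossing meets one of them, and their number has an exponential tail by RSW and the BK inequality.

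Condition on $\gamma_j$ and on the sites of $\Pi$ below it. The other sites are still independent. Choose $J$ disjoint vertical strips of width $10b\asymp a/J$ through $\Pi$. In each strip, let $y$ be a highest site of $\gamma_j$ in the central substrip of width $b$. Let $Q$ be the set of sites of that substrip with heights in $(y_2,y_2+b]$. These sites are unexplored.

Replace the explored sites by an independent copy. The number of sites of $Q$ that are now joined to $\partial B(y,4b)$ has mean at least $cV(b)$. Its second moment is at most $CV(b)^2$, by the preceding proof with one arm in place of four. By the Paley--Zygmund inequality, RSW and the Harris inequality, the following has probability at least $c$: at least $cV(b)$ sites of $Q$ are joined inside $B(y,4b)$ to an open circuit surrounding $B(y,2b)$.

The circuit meets $\gamma_j$. Also, the first explored site on any path from $Q$ inside the strip lies on $\gamma_j$. So these sites of $Q$ are joined to $\gamma_j$ in the original configuration, inside $B(x,r)$.

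The $J$ trials are conditionally independent, so they all fail with probability at most $(1-c)^J$. Take $J$ large and sum over $j$ and $\Pi$.
\end{proof}

\end{document}
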